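# The threshold for Steiner systems in random hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all fixed $q>r\ge 2$, we prove that the threshold for the binomial random $q$-uniform hypergraph on $n$ vertices to contain an $(n,q,r)$-Steiner system is $\Theta(n^{-(q-r)}\log n)$, where $n$ satisfies the necessary divisibility conditions. This proves a conjecture of Kang, Kelly, Kühn, Methuku and Osthus. The case $r=q-1$ improves Simkin's bound $n^{-\varepsilon}$ to the optimal $O(\log n/n)$, as he conjectured. The main new ingredient is a construction of absorbers from the Sauer–Shelah lemma.

## 1. Introduction

An *$(n,q,r)$-Steiner system* is a family of $q$-subsets of $[n]$ that covers every $r$-subset exactly once. Call $n$ *admissible* if $\binom{q-i}{r-i}$ divides $\binom{n-i}{r-i}$ for all $0\le i<r$. This condition is necessary, and Keevash [13] proved that it is sufficient for large $n$. Other proofs appear in [8, 5, 15].

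Let $\mathcal H_q(n;p)$ contain each $q$-subset of $[n]$ independently with probability $p$. We ask when it contains a Steiner system.

### Previous results

- For $r=1$ this is Shamir's problem. Johansson, Kahn and Vu [10] showed that the threshold is $n^{-(q-1)}\log n$.
- For $r=q-1$, Simkin [20] proved that $p\ge n^{-\varepsilon}$ suffices, with probability $1-n^{-\omega(1)}$, for some small $\varepsilon=\varepsilon(q)>0$. He conjectured that the threshold is $\Theta(\log n/n)$.
- For $(q,r)=(3,2)$, Sah, Sawhney and Simkin [18] proved the bound $n^{-1+o(1)}$. Kang, Kelly, Kühn, Methuku and Osthus [12] improved it to $O(\log^2 n/n)$. Jain and Pham [9] and Keevash [14] independently obtained the optimal $O(\log n/n)$.
- For $r=2$, Delcourt, Kelly and Postle [4] proved that $p\ge n^{-(q-6)/2-\beta}$ suffices for some small $\beta>0$. They remark that their method gives $n^{-\varepsilon}$ for general $q>r$.

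Kang et al. [12] conjectured that the threshold is $n^{-(q-r)}\log n$ for all $q>r$. To my knowledge, even the exponent of $n$ was unknown for every pair with $r\ge2$ other than $(3,2)$. Recent related work treats spread distributions on Latin squares [16] and fractional clique decompositions of random $r$-graphs [11, 21].

### New results

We prove the conjecture for all parameters.

**Theorem 1.** For all integers $q>r\ge2$ there are $c>0$ and $n_0$ such that, for every admissible $n\ge n_0$ and every $p\in[0,1]$,
$$\mathbb P\big[\mathcal H_q(n;p)\text{ contains no }(n,q,r)\text{-Steiner system}\big]\le n^r\exp(-c\,p\,n^{q-r}).$$
The threshold for containing an $(n,q,r)$-Steiner system is $\Theta(n^{-(q-r)}\log n)$.

In particular, the conclusion of Simkin's theorem, including its probability bound, holds for all $p=\omega(\log n/n)$. The exponential rate in Theorem 1 is also optimal up to the constant $c$: for $p\le 1/2$, a given $r$-set is uncovered with probability at least $\exp(-2pn^{q-r})$. We do not determine the sharp constant in the threshold, or the hitting time.

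Theorem 1 follows from the existence of an optimally spread distribution.

**Theorem 2.** For all integers $q>r\ge2$ there is $C$ such that, for every large admissible $n$, there is a random $(n,q,r)$-Steiner system $\mathcal D$ with
$$\mathbb P[\mathcal S\subseteq\mathcal D]\le\big(Cn^{-(q-r)}\big)^{|\mathcal S|}$$
for every family $\mathcal S$ of $q$-sets.

### The idea

We follow the outline of Delcourt and Postle [5]: set aside a random reserve, build an absorber for it, cover everything else, and absorb. Their absorber only ever uses blocks from a fixed sparse family $\mathcal F$, so it is not spread.

The remedy in [18, 4] is to attach to each such block a random gadget, called a *spread booster*, which can be used in its place. However, the blocks of one bounded gadget are strongly correlated. As explained in [4], this prevents such gadgets from giving the right exponent.

We remove these correlations as follows. Take many random gadgets and look at the blocks in one fixed position. They form a packing $\mathcal P$ of high entropy, whereas the set of $r$-sets covered by $\mathcal P$ has much lower entropy. This set therefore has many other decompositions, even inside a sparse, independent random family of blocks.

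By the Sauer–Shelah lemma, these decompositions shatter half of $\mathcal P$. The other half of $\mathcal P$ then absorbs *any* subset of the shattered half. We discard the gadgets of the other half, keep just this one block from each, and move on to the next position.

A constant proportion of the gadgets survives, and their correlated blocks are never needed. Each discarded gadget contributes only one block, so its internal correlations do not matter either.

This construction occupies Sections 3 and 4. Its counting step is in the spirit of [1, 6], and gaining spread from random subsets of edges is an idea used in [12]. Sections 5–7 complete the proof without losing any logarithmic factor.

## 2. Preliminaries

### Notation

Fix $q>r\ge2$ and put
$$d=q-r,\qquad k=\binom qr\ge3 .$$
Throughout, $n$ is large, and *whp* means with probability $1-o(1)$. Implicit constants and rates depend only on $q$, $r$ and the fixed exponents $a,\alpha$ introduced below.

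An *edge* is an $r$-set, a *graph* is a set of edges, and a *block* is a $q$-set. The complete graph on $[n]$ is $K_n^r$. For a block $Q$ put $\partial Q=\binom Qr$, and for a family $\mathcal F$ of blocks put $\partial\mathcal F=\bigcup_{Q\in\mathcal F}\partial Q$.

A *packing* is a family of blocks no two of which share an edge. A *decomposition of $G$ in $\mathcal H$* is a packing $\mathcal P\subseteq\mathcal H$ with $\partial\mathcal P=G$. A graph is *divisible* if, for $0\le i<r$, the number of its edges containing any given $i$-set is a multiple of $\binom{q-i}{r-i}$. Every graph with a decomposition is divisible.

For a family of edges or blocks, $\Delta_j$ is the largest number of members containing a $j$-set. Write $\Delta=\Delta_{r-1}$. We often use the bound $\Delta_j\le n^{r-1-j}\Delta$ for $0\le j\le r-1$.

Let $w$ be a nonnegative function on blocks, possibly constant. A random family $\mathcal H$ of blocks is *$w$-spread* if
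$$\mathbb P[\mathcal S\subseteq\mathcal H]\le\prod_{Q\in\mathcal S}w(Q)\qquad\text{for every packing }\mathcal S .$$
Only packings are tested, and $\mathcal H$ itself need not be a packing. Summing over the ways to split $\mathcal S$ in two gives the following rule.

**Union rule.** Suppose that $\mathcal H_1$ is $w_1$-spread, and that $\mathcal H_2$ is $w_2$-spread conditionally on any outcome of the construction of $\mathcal H_1$, where $w_1,w_2$ are deterministic. Then $\mathcal H_1\cup\mathcal H_2$ is $(w_1+w_2)$-spread.

If a stage of a random construction fails or aborts, then it and all later stages output the empty family.

### Quoted results

The first is Bell's quantitative form [2, Theorem 3] of the Park–Pham theorem [17]; see also [6]. We state it for spread measures. This is a special case, since a family supporting a $\sigma$-spread measure is not $\sigma$-small.

**Theorem A.** There is an absolute constant $K_A$ with the following property. Let $D$ be a random subset of a finite set $V$, always of size at most $\ell$, where $\ell\ge2$. Suppose that $\mathbb P[S\subseteq D]\le\sigma^{|S|}$ for all $S\subseteq V$. If $0<\epsilon<1$ and $K_A\sigma\log(\ell/\epsilon)\le p\le1$, then a $p$-random subset of $V$ contains a possible value of $D$ with probability at least $1-\epsilon$.

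The second is the Refined Omni-Absorber Theorem of Delcourt and Postle [5].

**Theorem B.** There are $C_B,\epsilon_B>0$, depending on $q$ and $r$, with the following property. Let $G\subseteq K_n^r$ have every $(r-1)$-set in at least $(1-\epsilon_B)n$ edges, and let $X\subseteq G$ satisfy $\Delta(X)\le n/C_B$. Then there are a graph $A\subseteq G\setminus X$ and a family $\mathcal F$ of blocks such that:

- $\Delta(A)\le C_B\max\{\Delta(X),\,n^{1-1/r}\log n\}$;
- $\partial\mathcal F\subseteq X\cup A$ and $\Delta_r(\mathcal F)\le C_B$;
- for every divisible $X'\subseteq X$, the graph $A\cup X'$ has a decomposition in $\mathcal F$.

The third is a case of the Boost Lemma of Glock, Kühn, Lo and Osthus [8, Lemma 6.3], in the form given in [15, Lemma 2.3].

**Theorem C.** Let $n$ be large, and let $J\subseteq K_n^r$ satisfy $\Delta(K_n^r\setminus J)\le2^{-4q}n$. Then there is a family $\mathcal K$ of blocks with $\partial\mathcal K\subseteq J$ such that every edge of $J$ lies in $(\frac12\pm n^{-1/3})\binom nd$ members of $\mathcal K$.

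The fourth is Keevash's clique exchange gadget [15, Lemma 3.1].

**Theorem D.** There is a finite graph $\Omega$ with two decompositions $\Upsilon^+,\Upsilon^-$ and a block $R\in\Upsilon^+$ such that the following holds. For $e\in\partial R$, let $R_e$ be the block of $\Upsilon^-$ containing $e$. Then:

- **(D1)** $R_e\cap R=e$, and the sets $R_e\setminus R$ are pairwise disjoint;
- **(D2)** every edge of $\Omega$ contained in $\bigcup_eR_e$ is contained in a single $R_e$.

We also use Chernoff bounds and two classical facts.

*Sauer–Shelah lemma* [19]. A family of sets *shatters* $S$ if every subset of $S$ is the intersection of $S$ with a member of the family. A family of subsets of an $N$-set that shatters no set of size at least $s$ has at most $\sum_{i<s}\binom Ni$ members.

*Freedman's inequality* [7]. Suppose that a martingale starts at $0$, has increments bounded by $B$ in absolute value, and has total conditional variance at most $V$. Then its absolute value ever reaches $t$ with probability at most $2\exp(-t^2/(2V+2Bt))$.

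We need one more standard estimate.

**Lemma 3.** Let $(Z_u)$ be finitely many random variables with values in $[0,B]$. Suppose that $\mathbb E\prod_{u\in U}Z_u\le\prod_{u\in U}\mu_u$ for every index set $U$. Then
$$\mathbb P\Big[\sum_uZ_u\ge t\Big]\le\exp\Big(\frac{2\sum_u\mu_u-t}{B}\Big).$$

*Proof.* On $[0,B]$ we have $\exp(z/B)\le1+2z/B$. Expanding the product gives $\mathbb E\exp(\sum_uZ_u/B)\le\prod_u(1+2\mu_u/B)$. Now apply Markov's inequality. ∎

The hypothesis holds, in particular, if the $Z_u$ are revealed one at a time and each has conditional mean at most $\mu_u$.

### Theorem 2 implies Theorem 1

Apply Theorem A with $\sigma=Cn^{-d}$, $\ell=n^r$ and $\epsilon=n^r\exp(-p/(K_A\sigma))$. This gives the probability bound, which is trivial if $\epsilon\ge1$.

For the standard lower bound on the threshold, put $D=\binom{n-r}{d}$ and $p=(\log n)/D$. The number of edges in no block of $\mathcal H_q(n;p)$ has mean $\binom nr(1-p)^D\to\infty$. Two distinct edges are both uncovered with probability at most $(1-p)^{2D-n^{d-1}}=(1+o(1))(1-p)^{2D}$. By Chebyshev's inequality, whp some edge is uncovered. ∎

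### Gadgets and boosters

Fix $\Omega$ as in Theorem D. We call $R$ its *root*, the blocks $R_e$ its *petals*, and $\Omega^\circ=\Omega\setminus\partial R$ its *body*. The other blocks of $\Upsilon^+\cup\Upsilon^-$ are its *inner blocks* $B_1,\dots,B_L$. Put
$$h=|\Omega^\circ|,\qquad v=|V(\Omega)\setminus R| .$$
An inner block contains no edge of $\partial R$. Hence:

> Every inner block, and every edge of the body, has at most $r-1$ vertices in $R$.

A *gadget rooted at $Q$* is an injection $\phi:V(\Omega)\to[n]$ with $\phi(R)=Q$. Its petals, body and inner blocks are the images of those of $\Omega$.

**Definition.** Let $W$ be a graph and let $\mathcal H,\mathcal F$ be families of blocks. We say that $(W,\mathcal H)$ *boosts* $\mathcal F$ if $W\cap\partial\mathcal F=\emptyset$ and, for every packing $\mathcal S\subseteq\mathcal F$, the graph $W\cup\partial\mathcal S$ has a decomposition in $\mathcal H$.

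**Observation 4.** Suppose that each $Q\in\mathcal F$ has a gadget $\phi_Q$ rooted at $Q$, and that the bodies are disjoint from each other and from $\partial\mathcal F$. Then the union of the bodies, together with the family of all petals and inner blocks, boosts $\mathcal F$.

Indeed, use $\phi_Q(\Upsilon^-)$ for $Q\in\mathcal S$, and $\phi_Q(\Upsilon^+\setminus\{R\})$ for $Q\notin\mathcal S$.

## 3. Shattering

Fix a family $\mathcal N$ of blocks. Call a packing $\mathcal P$ *flexible* if the decompositions of $\partial\mathcal P$ in $\mathcal N\cup\mathcal P$ shatter some $\mathcal P^*\subseteq\mathcal P$ with $|\mathcal P^*|\ge|\mathcal P|/2$. Otherwise call $\mathcal P$ *rigid*.

**Lemma 5.** Let $\mathcal P$ be flexible, with $\mathcal P^*$ as above, and put $\mathcal E=\mathcal P\setminus\mathcal P^*$. Then $(\partial\mathcal E,\ \mathcal N\cup\mathcal E)$ boosts $\mathcal P^*$.

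*Proof.* Let $\mathcal S\subseteq\mathcal P^*$. Choose a decomposition $\mathcal P'$ of $\partial\mathcal P$ in $\mathcal N\cup\mathcal P$ with $\mathcal P'\cap\mathcal P^*=\mathcal P^*\setminus\mathcal S$. Then $\mathcal P'\setminus\mathcal P^*$ is contained in $\mathcal N\cup\mathcal E$ and decomposes $\partial\mathcal E\cup\partial\mathcal S$. ∎

**Lemma 6.** Let $G$ be a graph, let $\mathcal K$ be the family of all blocks $Q$ with $\partial Q\subseteq G$, and let $\mathcal N$ be a $p$-random subset of $\mathcal K$. Let $\ell\ge1$ be an integer, and suppose that $|G|\le x\ell$ and $p|\mathcal K|\le y\ell$, where $x,y\ge1$. Then
$$\sum_{\mathcal P}p^\ell\,\mathbb P[\mathcal P\text{ is rigid}]\le\big(3x^k\sqrt y\big)^\ell,$$
where the sum is over all packings $\mathcal P\subseteq\mathcal K$ of size $\ell$.

*Proof.* Whether $\mathcal P$ is rigid depends only on $\mathcal N\setminus\mathcal P$. So the sum is the expected number of rigid packings of size $\ell$ that are contained in $\mathcal N$.

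Fix $\mathcal N$ and a graph $W\subseteq G$ with $k\ell$ edges. Consider the family of rigid packings $\mathcal P\subseteq\mathcal N$ with $\partial\mathcal P=W$. Suppose that it shatters a set $\mathcal P^*$ of size at least $\ell/2$. Then $\mathcal P^*$ is contained in some member $\mathcal P$. All members are decompositions of $\partial\mathcal P$ in $\mathcal N$, so $\mathcal P$ is flexible, a contradiction. By the Sauer–Shelah lemma, the family has at most $\sum_{i<\ell/2}\binom{|\mathcal N|}i$ members.

There are $\binom{|G|}{k\ell}\le(3x/k)^{k\ell}\le x^{k\ell}$ choices of $W$. Finally,
$$\mathbb E\sum_{i<\ell/2}\binom{|\mathcal N|}{i}\le\sum_{i<\ell/2}\frac{(y\ell)^i}{i!}\le y^{\ell/2}3^\ell .\qquad∎$$

## 4. Boosting an arbitrary sparse family

We build the booster in $T=\lceil\log^2n\rceil$ rounds. Each round has its own host graph, which has many symmetries.

**Lemma 7.** There are an integer $m$ with $T\le m\le(\log n)^{O(1)}$, a partition of $[n]$ into $m$ parts whose sizes differ by at most one, and disjoint graphs $G_1^*,\dots,G_T^*$ with union $G^*$, such that:

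- **(a)** each $G_i^*$ is invariant under the group $\Pi$ of permutations that map every part to itself;
- **(b)** $\Delta(G^*)\le3n/T$;
- **(c)** for every block $Q$ and every $i\le T$, there are $v$ distinct parts, all disjoint from $Q$, with the following property. If $Z$ consists of one vertex from each of them, then every edge inside $Q\cup Z$ that meets $Z$ lies in $G_i^*$.

*Proof.* Put $g=\binom{q+v}r$ and $m=T^{2g+1}$, and take any partition into $m$ parts of the required sizes. The *type* of a vertex set is the multiset of the parts of its vertices. Colour the types of size $r$ independently and uniformly with $T^2$ colours. For $i\le T$, let $G_i^*$ consist of the edges whose type has colour $i$. Then (a) holds.

A type of size $r-1$ has $m$ extensions to a type of size $r$. By a Chernoff bound, whp in every case at most $2m/T$ of them have a colour in $[T]$. This gives (b).

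For (c), fix $i$ and the type of $Q$. Choose $\lfloor(m-q)/v\rfloor$ disjoint groups of $v$ parts, none of which meets $Q$. Each group works with probability at least $T^{-2g}$. These events involve disjoint sets of types, so they are independent. Thus all groups fail with probability $\exp(-\Omega(T))$. A union bound over at most $Tm^q$ choices finishes the proof. ∎

Fix these objects for the rest of the paper. For a constant $a\in(0,1)$, call a family $\mathcal F$ of blocks *$a$-sparse* if
$$\Delta_r(\mathcal F)\le2,\qquad\Delta(\mathcal F)\le n^{1-a},\qquad\partial\mathcal F\cap G^*=\emptyset .$$
The next lemma is the core of the proof.

**Lemma 8.** There are constants $c_0,C_0>0$ such that the following holds. Let $\mathcal F$ be $a$-sparse and let $i\le T$. Then there is a random triple $(\mathcal F',W,\mathcal H)$ such that:

1. always $\mathcal F'\subseteq\mathcal F$, $W\subseteq G_i^*$, and $(W,\mathcal H)$ boosts $\mathcal F'$;
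2. $\mathbb E|\mathcal F'|\ge c_0|\mathcal F|$;
3. $\mathcal H$ is $(w_{\mathcal F}/T)$-spread, where
$$w_{\mathcal F}(Q)=n^{-d}\big(1+(\log n)^{C_0}\,|\partial Q\cap\partial\mathcal F|\big).$$

*Proof.* We may assume that $\mathcal F\neq\emptyset$. Put
$$\Lambda=m^{2q+1},\quad K=\Lambda^{8k+6},\quad\rho=\frac1{K\Lambda},\quad\theta=\frac\rho{\Lambda^2},\quad\nu=\Big\lfloor\frac{\rho^{-h}}{10}\Big\rfloor,\quad p_0=\rho^{1-k}n^{-d}.$$
Each of $\Lambda$, $K$, $1/\rho$, $1/\theta$ and $\nu$ tends to infinity and is at most $(\log n)^{O(1)}$.

**Step 1: copies of $\mathcal F$.** The counting argument needs many roots. We therefore work with many copies of $\mathcal F$ at once, and select one at the end.

Let $t=\lfloor\theta n^r/|\mathcal F|\rfloor$ and $M=t|\mathcal F|$. Since $|\mathcal F|\le n^{r-a}$, we have $\theta n^r/2\le M\le\theta n^r$. We claim that there are $\pi_1,\dots,\pi_t\in\Pi$ for which the indexed family $\mathcal R=(\pi_s(Q))_{s\in[t],\,Q\in\mathcal F}$, counted with multiplicity, satisfies
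$$\Delta_{r-1}(\mathcal R)\le m^r\theta n,\qquad\Delta_r(\mathcal R)\le\log^2n. \tag{1}$$

To see this, choose the $\pi_s$ independently and uniformly. For $j\in\{r-1,r\}$, a given $j$-set lies in $O(\theta m^jn^{r-j})$ members of $\mathcal R$ on average. One copy of $\mathcal F$ contributes at most $n^{1-a}$ when $j=r-1$, and at most $2$ when $j=r$. As $\theta m^r=o(1)$, Lemma 3 and a union bound give (1) whp. Fix such permutations.

We call the $M$ indexed members of $\mathcal R$ *roots*. For each root $x$, fix a bijection from $R$ to $x$. Also fix a bijection from $V(\Omega)\setminus R$ to the $v$ parts given by Lemma 7(c) for $x$ and $i$. Let $\psi_x$ be the random gadget rooted at $x$ that sends each vertex outside $R$, independently, to a uniform vertex of its part. Its body always lies in $G_i^*$.

Let $Z\subseteq[n]$ have size $q+v$. Let $U\subseteq V(\Omega)$ have size at most $q+1$, and put $j=|U\cap R|$. Then $\sum_x\mathbb P[\psi_x(U)\subseteq Z]=O\big(\Delta_j(\mathcal R)(m/n)^{|U|-j}\big)$. By (1),
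$$\sum_x\mathbb P[\psi_x(U)\subseteq Z]\le\begin{cases}\Lambda\theta\,n^{r-|U|}&\text{if }j\le r-1,\\ n^{r-|U|+o(1)}&\text{if }j\le r.\end{cases} \tag{2}$$

**Step 2: the random objects.** Let $G$ be a $\rho$-random subgraph of $K_n^r$. Independently, for each root $x$, sample $\nu$ independent copies of $\psi_x$. These $\nu M$ indexed gadgets are the *candidates*. A candidate is *present* if its body lies in $G$.

Let $\mathcal K$ be the family of blocks $Q$ with $\partial Q\subseteq G$. Given $G$, let $\mathcal N$ be a $Kp_0$-random subset of $\mathcal K$, independent of the candidates. Note that $Kp_0=o(1)$.

The *load* of a block $Q$ is
$$\lambda(Q)=\sum_{\text{candidates }\phi}\mathbb P[\phi\text{ is present and has }Q\text{ as an inner block}\mid G].$$
It depends only on $G$. Call $Q$ *light* if $\lambda(Q)\le p_0$.

Call a family $\mathcal S$ of blocks *represented* if its members are light and can be assigned to distinct present candidates, each as an inner block of its candidate. Given $G$, the candidates are independent. Summing over assignments therefore gives
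$$\mathbb P[\mathcal S\text{ is represented}\mid G]\le p_0^{|\mathcal S|}\,\mathbf 1[\partial\mathcal S\subseteq G]. \tag{3}$$

**Step 3: many candidates are good.** Call a present candidate *good* if:

- (i) no other present candidate has the same root;
- (ii) its body is disjoint from the bodies of all other present candidates;
- (iii) all its inner blocks are light.

Condition on the value of one candidate $\phi$ and on its being present. This fixes the edges of $\phi(\Omega^\circ)$ to be in $G$. It does not affect the other edges or the other candidates. Let $Z=\phi(V(\Omega))$.

Another candidate with the same root shares a non-root vertex with $\phi$ with probability $O(m/n)$. If it does not, the two bodies are disjoint. So (i) fails with probability at most $\nu(\rho^h+O(m/n))\le1/10+o(1)$.

Now let $U$ be an edge of $\Omega^\circ$ or an inner block of $\Omega$, and put
$$\Sigma(U)=\nu\sum_x\mathbb E\Big[\mathbf 1[\psi_x(U)\subseteq Z]\ \rho^{|\psi_x(\Omega^\circ)\setminus\phi(\Omega^\circ)|}\Big],$$
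where the expectation is over $\psi_x$ only. If $\psi_x$ maps $U$ and no further vertex into $Z$, then the two bodies share at most $\binom{|U|}r$ edges. If it maps a further vertex $u$ into $Z$, we apply (2) to $U\cup\{u\}$, which has at most $r$ vertices in $R$. Hence
$$\Sigma(U)\le\nu\rho^{h-\binom{|U|}r}\Lambda\theta\,n^{r-|U|}+n^{r-|U|-1+o(1)}\le\Lambda^{-1}\rho^{1-\binom{|U|}r}n^{r-|U|}.$$

When $U$ is an edge, this bound is $1/\Lambda$. So (ii) fails with probability at most $h/\Lambda$.

When $U$ is an inner block, the bound is $p_0/\Lambda$. So each inner block of $\phi$ has conditional expected load at most $Lp_0/\Lambda$. By Markov's inequality, (iii) fails with probability at most $L^2/\Lambda$.

Let $\Gamma_0$ be the set of good candidates. We have shown that $\mathbb E|\Gamma_0|\ge0.8\,\rho^h\nu M\ge M/15$. By (i), always $|\Gamma_0|\le M$. Therefore
$$\mathbb P\big[|\Gamma_0|\ge M/30\big]\ge1/30. \tag{4}$$

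**Step 4: large represented packings are flexible.** By Markov's inequality, whp $|G|\le\Lambda\rho n^r$ and $|\mathcal K|\le\Lambda\rho^kn^q$. Fix such a $G$, and let $\ell\ge\ell_0:=\rho n^r/\Lambda^3$. Lemma 6 applies with $p=Kp_0$, $x=\Lambda^4$ and $y=K\Lambda^4$.

Given $G$, being represented depends only on the candidates, and being rigid depends only on $\mathcal N$. By (3), the expected number of represented rigid packings of size $\ell$ is at most
$$K^{-\ell}\big(3\Lambda^{4k}\sqrt{K\Lambda^4}\big)^\ell=(3/\Lambda)^\ell .$$
Summing over $\ell$, we see that whp every represented packing of size at least $\ell_0$ is flexible.

Say that the round *succeeds* if this holds and $|\Gamma_0|\ge M/30$. By (4), it succeeds with probability at least $1/40$. If it does not succeed, we let $\mathcal F'$, $W$ and $\mathcal H$ be empty. This satisfies property 1 and does not affect other rounds.

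**Step 5: the booster.** Suppose that the round succeeds. We construct $\Gamma_0\supseteq\Gamma_1\supseteq\dots\supseteq\Gamma_L$ with $|\Gamma_j|\ge|\Gamma_{j-1}|/2$. Given $\Gamma_{j-1}$, put
$$\mathcal P_j=\{\phi(B_j):\phi\in\Gamma_{j-1}\}.$$
By (ii) and (iii), this is a represented packing. Its size is $|\Gamma_{j-1}|\ge2^{-L}M/30\ge\ell_0$, so it is flexible. Choose a shattered subset $\mathcal P_j^*$ of at least half its size, and put
$$\Gamma_j=\{\phi\in\Gamma_{j-1}:\phi(B_j)\in\mathcal P_j^*\},\qquad\mathcal E_j=\mathcal P_j\setminus\mathcal P_j^* .$$

Let $\mathcal E=\bigcup_j\mathcal E_j$. **The family $\mathcal E$ consists of exactly one inner block from each candidate in $\Gamma_0\setminus\Gamma_L$.** In particular, the graphs $\partial\mathcal E_j$ are disjoint from each other and from the bodies of the members of $\Gamma_L$.

Choose $s\in[t]$ uniformly and independently of everything else. Let $\Gamma$ consist of the members of $\Gamma_L$ whose root belongs to the $s$-th copy of $\mathcal F$. By (i), their roots are distinct. Let $\widehat{\mathcal F}\subseteq\pi_s(\mathcal F)$ be the set of these roots, and put
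$$\widehat W=\partial\mathcal E\cup\bigcup_{\phi\in\Gamma}\phi(\Omega^\circ),\qquad\widehat{\mathcal H}=\mathcal N\cup\mathcal E\cup\{\text{petals of members of }\Gamma\}.$$
We have $\widehat W\subseteq G_i^*$. By Lemma 7(a), $G_i^*$ is disjoint from $\partial\pi_s(\mathcal F)$.

We check that $(\widehat W,\widehat{\mathcal H})$ boosts $\widehat{\mathcal F}$. Let $\mathcal S\subseteq\widehat{\mathcal F}$ be a packing. Observation 4 decomposes $\partial\mathcal S\cup\bigcup_{\phi\in\Gamma}\phi(\Omega^\circ)$ into petals and inner blocks. The blocks of the form $\phi(B_j)$ that it uses form a subset $\mathcal S_j$ of $\mathcal P_j^*$. By Lemma 5, $\partial\mathcal E_j\cup\partial\mathcal S_j$ has a decomposition in $\mathcal N\cup\mathcal E_j$. These $L$ decompositions, together with the petals used, decompose $\widehat W\cup\partial\mathcal S$ in $\widehat{\mathcal H}$.

Let $(\mathcal F',W,\mathcal H)$ be the image of $(\widehat{\mathcal F},\widehat W,\widehat{\mathcal H})$ under $\pi_s^{-1}$. Property 1 holds by Lemma 7(a). Property 2 holds because
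$$\mathbb E|\mathcal F'|\ge\frac1{40}\cdot\frac{2^{-L}M}{30\,t}=\frac{2^{-L}}{1200}\,|\mathcal F| .$$

**Step 6: spread.** Condition on $s$, and fix a packing $\mathcal S$. If $\mathcal S\subseteq\widehat{\mathcal H}$, then there is a partition $\mathcal S=\mathcal S^1\cup\mathcal S^2\cup\mathcal S^3$ such that:

- $\mathcal S^1\subseteq\mathcal N$;
- $\mathcal S^2$ is represented;
- every block of $\mathcal S^3$ is a petal of a candidate rooted in the $s$-th copy of $\mathcal F$, and none of these candidates is used in representing $\mathcal S^2$.

A block $Q\in\mathcal S^3$ can be assigned to a pair (candidate, petal position) in at most $2\nu|\partial Q\cap\partial\pi_s(\mathcal F)|$ ways. Indeed, we choose an edge of $Q$, then one of at most two roots in the $s$-th copy containing that edge, and then a candidate. The edge determines the petal position.

By (D1), different petals use disjoint sets of independent random vertices, even within one candidate. So each prescribed petal contributes an independent factor of at most $(2m/n)^d$.

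Given $G$ and the assignments, the three requirements concern independent random variables. Summing over assignments as in (3), the conditional probability for a fixed partition is at most
$$\mathbf 1\big[\partial(\mathcal S^1\cup\mathcal S^2)\subseteq G\big]\ (Kp_0)^{|\mathcal S^1|}\,p_0^{|\mathcal S^2|}\prod_{Q\in\mathcal S^3}2\nu\Big(\frac{2m}n\Big)^d|\partial Q\cap\partial\pi_s(\mathcal F)| .$$
As $\mathcal S$ is a packing, the indicator has expectation $\rho^{k(|\mathcal S^1|+|\mathcal S^2|)}$.

Now sum over partitions, apply $\pi_s^{-1}$, and average over $s$. We find that $\mathcal H$ is $w$-spread for
$$w(Q)=(K+1)\rho\,n^{-d}+2\nu(2m)^dn^{-d}\,|\partial Q\cap\partial\mathcal F| .$$
Since $(K+1)\rho\le2/\Lambda\le1/T$ and $2\nu(2m)^dT\le(\log n)^{O(1)}$, property 3 follows. ∎

**Proposition 9.** Let $\mathcal F$ be $a$-sparse. There is a random pair $(W,\mathcal H)$ such that $W\subseteq G^*$, the family $\mathcal H$ is $w_{\mathcal F}$-spread, and whp $(W,\mathcal H)$ boosts $\mathcal F$.

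*Proof.* For $i=1,\dots,T$, apply Lemma 8, with fresh randomness, to $i$ and the members of $\mathcal F$ that have not yet been boosted. This gives triples $(\mathcal F_i',W_i,\mathcal H_i)$. Put $W=\bigcup W_i$ and $\mathcal H=\bigcup\mathcal H_i$. Given the earlier rounds, each $\mathcal H_i$ is $(w_{\mathcal F}/T)$-spread. By the union rule, $\mathcal H$ is $w_{\mathcal F}$-spread.

The expected number of blocks that are never boosted is at most $(1-c_0)^Tn^r=o(1)$. So whp the $\mathcal F_i'$ partition $\mathcal F$. Then, for any packing $\mathcal S\subseteq\mathcal F$, the graphs $W_i\cup\partial(\mathcal S\cap\mathcal F_i')$ partition $W\cup\partial\mathcal S$, and each has a decomposition in $\mathcal H$. ∎

## 5. An optimally spread absorber

Proposition 9 loses a polylogarithmic factor on blocks that share an edge with $\mathcal F$. We recover this factor by applying it to a family whose edges are themselves random.

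**Proposition 10.** Fix $0<\alpha<1/r$. Let $X\subseteq K_n^r\setminus G^*$ satisfy $\Delta(X)\le2n^{1-\alpha}$. There is a random pair $(A,\mathcal H)$ such that $\mathcal H$ is $O(n^{-d})$-spread and, whp:

- $A\cap X=\emptyset$ and $\Delta(A)\le4n/T$;
- for every divisible $X'\subseteq X$, the graph $A\cup X'$ has a decomposition in $\mathcal H$.

*Proof.* Apply Theorem B to $X$ inside $K_n^r\setminus G^*$, obtaining $A_0$ and $\mathcal F_0$. Then $\Delta_r(\mathcal F_0)=O(1)$, and both $\Delta(A_0)$ and $\Delta(\mathcal F_0)$ are $O(n^{1-\alpha})$.

**Attaching gadgets.** Go through the blocks $x\in\mathcal F_0$ in a fixed order. For each $x$, fix a bijection $R\to x$. Choose $\phi_x$ uniformly among the gadgets extending this bijection whose body avoids $G^*\cup X\cup A_0$ and all earlier bodies. Let $A_1$ be the union of the bodies chosen so far. Abort if $\Delta(A_1)$ ever exceeds $n^{1-\alpha/2}$.

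We compare $\phi_x$ with the *free law*, which sends the vertices outside $R$ to independent uniform elements of $[n]$. Before an abort, the forbidden graph has $\Delta=o(n)$, so a free map is valid with probability $1-o(1)$. Hence, given the past, the law of $\phi_x$ is at most twice the free law.

For an $(r-1)$-set $I$, the free probabilities of the events $I\subseteq\phi_x(V(\Omega))$ sum over $x$ to
$$O\Big(\sum_{j\le r-1}\Delta_j(\mathcal F_0)\,n^{-(r-1-j)}\Big)=O(n^{1-\alpha}).$$
Each such event adds at most $h$ to the degree of $I$ in $A_1$. By Lemma 3, whp we do not abort.

Let $\mathcal H_1$ be the family of petals of these gadgets, and let $\mathcal F_1$ be the family of their inner blocks. Then $\partial\mathcal F_1\subseteq A_1$ and $\Delta_r(\mathcal F_1)\le2$. Double counting gives $\Delta(\mathcal F_1)\le2\Delta(A_1)/(d+1)\le n^{1-\alpha/2}$. So $\mathcal F_1$ is $(\alpha/2)$-sparse.

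**Claim.** Let $\beta=\alpha/(3h)$. There is a constant $C_1$ such that, for every packing $\mathcal S$ and every graph $Y$ disjoint from $\partial\mathcal S$,
$$\mathbb P[\text{no abort},\ \mathcal S\subseteq\mathcal H_1,\ Y\subseteq A_1]\le(C_1n^{-d})^{|\mathcal S|}\,n^{-\beta|Y|}. \tag{5}$$

*Proof of the claim.* We may assume that $\Delta(Y)\le n^{1-\alpha/2}$, since otherwise the event is impossible. If the event occurs, record the following data.

- For each $Q\in\mathcal S$, record a root and a petal position that produce $Q$. There are $O(1)$ choices for each $Q$, as $\Delta_r(\mathcal F_0)=O(1)$. Call these petals *prescribed*, and let $\mathcal X$ be the set of recorded roots.
- Record the set $\mathcal X'\subseteq\mathcal X$ of roots whose body meets $Y$. There are at most $2^{|\mathcal S|}$ choices.
- For each root outside $\mathcal X$ whose body meets $Y$, pick one edge of $Y$ in that body. Record the set $Y'$ of these edges. There are at most $2^{|Y|}$ choices.

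Each body has $h$ edges, so $|\mathcal X'|+|Y'|\ge|Y|/h$. We bound the probability of given data using the free law, at the cost of a factor $2$ for each root involved.

By (D1), each prescribed petal contributes a factor $O(n^{-d})$.

Let $x\in\mathcal X'$, and let $f\in\Omega^\circ$ satisfy $\phi_x(f)\in Y$. Since $Y\cap\partial\mathcal S=\emptyset$, the edge $f$ is not contained in a prescribed petal of $x$. It follows that $f$ has a vertex outside $R$ and outside all prescribed petals of $x$. Indeed, otherwise (D2) puts $f$ in a single petal. As $f\not\subseteq R$, this petal shares a non-root vertex with a prescribed petal, so by (D1) it is itself prescribed. Exposing this extra vertex last, and summing over $f$, gives a further factor $h\Delta(Y)/n\le hn^{-\alpha/2}$ for each $x\in\mathcal X'$.

The edges of $Y'$ lie in the bodies of distinct roots outside $\mathcal X$. Summing over the choice of its root, each such edge contributes a factor
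$$O\Big(\sum_{j\le r-1}\Delta_j(\mathcal F_0)\,n^{-(r-j)}\Big)=O(n^{-\alpha}).$$

In total, the probability is at most $(O(n^{-d}))^{|\mathcal S|}\,2^{|Y|}\,(O(n^{-\alpha/2}))^{|Y|/h}$. This proves the claim.

**Boosting the inner blocks.** If there was no abort, apply Proposition 9 to $\mathcal F_1$, obtaining $(W,\mathcal H_2)$. Put
$$A=A_0\cup A_1\cup W,\qquad\mathcal H=\mathcal H_1\cup\mathcal H_2 .$$
The graphs $X,A_0,A_1,W$ are disjoint, and $\Delta(A)\le4n/T$.

Suppose that $(W,\mathcal H_2)$ boosts $\mathcal F_1$, as it does whp. Let $X'\subseteq X$ be divisible. Then $A_0\cup X'$ has a decomposition in $\mathcal F_0$. By Observation 4, $A_0\cup A_1\cup X'$ has a decomposition in $\mathcal H_1\cup\mathcal F_1$. Its blocks from $\mathcal F_1$ form a packing, whose edges can be decomposed together with $W$ in $\mathcal H_2$. So $A\cup X'$ has a decomposition in $\mathcal H$.

Finally, for a packing $\mathcal S$, Proposition 9 gives
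$$\mathbb P[\mathcal S\subseteq\mathcal H]\le\mathbb E\Bigg[\mathbf 1[\text{no abort}]\prod_{Q\in\mathcal S}\Big(\mathbf 1[Q\in\mathcal H_1]+n^{-d}+n^{-d}(\log n)^{C_0}\sum_{e\in\partial Q}\mathbf 1[e\in A_1]\Big)\Bigg].$$
Expand the product. Since $\mathcal S$ is a packing, (5) applies to every term. The result is at most
$$\big(C_1n^{-d}+n^{-d}+k(\log n)^{C_0}n^{-d-\beta}\big)^{|\mathcal S|}\le\big((C_1+2)n^{-d}\big)^{|\mathcal S|}.\qquad∎$$

## 6. An optimally spread near-decomposition

We use the random greedy packing process. The control of degrees in Step 1 below is standard; compare [3]. Steps 2 and 3 give optimal spread for packings of every size.

**Proposition 11.** There is $b=b(q,r)\in(0,1)$ with the following property. If $J\subseteq K_n^r$ and $\Delta(K_n^r\setminus J)\le2^{-4q}n$, then there is an $O(n^{-d})$-spread random packing $\mathcal M$ with $\partial\mathcal M\subseteq J$ such that whp $\Delta(J\setminus\partial\mathcal M)\le n^{1-b}$.

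*Proof.* Take $\mathcal K$ from Theorem C. Put
$$N=n^r,\qquad D_i=\frac12\binom nd\exp\Big(-\frac{(k-1)i}N\Big),\qquad\eta=\frac1{4k},\qquad\kappa=n^{-1/2}.$$
Let $\tau=\lfloor\gamma N\log n\rfloor$, where the constant $0<\gamma\le1/(2k)$ is chosen below. For $i\le\tau$, two distinct edges lie in at most $n^{d-1}\le\kappa D_i$ common blocks.

Start with $J_0=J$. At time $i$, let $\mathcal K_i=\{Q\in\mathcal K:\partial Q\subseteq J_i\}$, and let $\deg_i(e)$ be the number of members of $\mathcal K_i$ containing $e$. Put
$$\delta_i=\max_{e\in J_i}\big|\deg_i(e)/D_i-1\big| ,$$
with $\delta_i=0$ if $J_i$ is empty. For $i=0,\dots,\tau-1$, proceed as follows.

- If $\delta_i>\eta$, abort, and by convention put $J_j=\emptyset$ for all $j>i$.
- Otherwise *execute step $i$*. Choose at most one member of $\mathcal K_i$, each with probability exactly $1/(ND_i)$, and delete its edges from $J_i$ to obtain $J_{i+1}$.

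The choice is possible because $|\mathcal K_i|\le(1+\eta)ND_i/k\le ND_i$.

**Step 1: whp there is no abort.** Fix $e\in J$. If step $i$ is executed and $e\in J_{i+1}$, put
$$z_i=\frac{\deg_{i+1}(e)}{D_{i+1}}-\frac{\deg_i(e)}{D_i},\qquad y_i=\deg_i(e)-\deg_{i+1}(e).$$
Otherwise put $z_i=y_i=0$.

Condition on a history in which $e\in J_i$ and step $i$ is executed. Then $0\le y_i\le k\kappa D_i$. For each $Q\in\mathcal K_i$ containing $e$, the number of members of $\mathcal K_i$ that share an edge with $Q$ but do not contain $e$ is $(k-1+O(\delta_i+\kappa))D_i$. Therefore
$$\mathbb Ey_i=\deg_i(e)\,\frac{k-1+O(\delta_i+\kappa)}N .$$
Also $\mathbb P[e\notin J_{i+1}]=O(1/N)$, and
$$z_i=\mathbf 1[e\in J_{i+1}]\,\frac{\deg_i(e)}{D_i}\Big(\exp\Big(\frac{k-1}N\Big)-1\Big)-\frac{y_i}{D_{i+1}} .$$
The main terms cancel in expectation, and we obtain
$$|\mathbb Ez_i|\le\frac{C_2(\delta_i+\kappa)}N,\qquad|z_i|=O(\kappa),\qquad\mathbb E|z_i|=O(1/N),$$
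where $C_2$ depends only on $k$.

The martingale part of $\sum z_i$ thus has increments $O(\kappa)$ and total conditional variance $O(\kappa\log n)$. By Freedman's inequality, whp its absolute value stays below $n^{-1/5}$ for all $e$ and all times. As $\delta_0\le2n^{-1/3}$, at every time $i$ reached by the process we then have
$$\delta_i\le2n^{-1/5}+\frac{C_2}N\sum_{j<i}\delta_j .$$
By induction, $\delta_i\le2n^{-1/5}(1+C_2/N)^i\le2n^{-1/5+C_2\gamma}$. Choose $\gamma$ so that $C_2\gamma\le1/10$. Then whp there is no abort.

**Step 2: edges that survive for a long time.** If step $i$ is executed and $Y\subseteq J_i$, then at least $|Y|D_i/(2k)$ members of $\mathcal K_i$ contain an edge of $Y$. Hence, for $i<j\le\tau$,
$$\mathbb P[Y\subseteq J_j\mid\text{history up to time }i]\le\exp\Big(-\frac{(j-i)|Y|}{2kN}\Big). \tag{6}$$

Put $b=\gamma/(4k)$. By (6) with $(i,j)=(0,\tau)$ and Lemma 3, whp $\Delta(J_\tau)\le n^{1-b}$.

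Fix a constant integer $K_0$ with $2k\exp(-K_0/(2k))\le\eta/4$. We claim that whp the following holds.

> **(∗)** For every executed step $i\le\tau-K_0N$ and every $e\in J_i$, at most $\eta D_i$ members of $\mathcal K_i$ contain both $e$ and another edge of $J_{i+K_0N}$.

Condition on the history up to time $i$. Give each edge $f\ne e$ a weight equal to the number of members of $\mathcal K_i$ containing both $e$ and $f$. Each weight is at most $\kappa D_i$, and the weights sum to at most $2kD_i$. By (6) and Lemma 3, the total weight of $J_{i+K_0N}$ exceeds $\eta D_i$ with probability at most $\exp(-\eta/(2\kappa))$. A union bound proves the claim.

Call the run *successful* if there is no abort, $\Delta(J_\tau)\le n^{1-b}$, and (∗) holds. Let $\mathcal M$ be the set of chosen blocks if the run is successful, and let it be empty otherwise.

**Step 3: spread.** Fix a packing $\mathcal S$ and distinct times $t_Q\in\{0,\dots,\tau-1\}$ for $Q\in\mathcal S$. Call these times *special*. We bound the probability that the run is successful and each $Q\in\mathcal S$ is chosen at step $t_Q$. Define the deterministic graphs
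$$Y_i=\bigcup_{Q\in\mathcal S:\ t_Q\ge i+K_0N}\partial Q .$$

On our event, each nonempty $Y_i$ is contained in $J_{i+K_0N}$. By (∗), each $e\in Y_i$ then lies in at least $(1-2\eta)D_i$ members of $\mathcal K_i$ that contain no other edge of $Y_i$.

So at every non-special step $i$, our event requires that at least $(1-2\eta)|Y_i|D_i$ members of $\mathcal K_i$ contain an edge of $Y_i$, and that none of them is chosen. Given any history, this requirement has probability at most $\exp(-(1-2\eta)|Y_i|/N)$. At step $t_Q$, the block $Q$ is chosen with conditional probability at most $1/(ND_{t_Q})$.

There are at most $N$ special steps, so
$$\sum_{i\text{ not special}}|Y_i|\ge k\sum_{Q\in\mathcal S}\big(t_Q-(K_0+1)N\big).$$
Note that $(1-2\eta)k=k-\frac12$. Multiplying the conditional bounds, our event has probability at most
$$\prod_{Q\in\mathcal S}\frac1{ND_{t_Q}}\exp\Big(-\big(k-\tfrac12\big)\Big(\frac{t_Q}N-K_0-1\Big)\Big)\le\prod_{Q\in\mathcal S}\frac{\exp(k(K_0+1))}{ND_0}\exp\Big(-\frac{t_Q}{2N}\Big).$$
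Since $\sum_{t\ge0}\exp(-t/(2N))\le3N$, summing over the times gives $\mathbb P[\mathcal S\subseteq\mathcal M]\le(O(1/D_0))^{|\mathcal S|}$, as required. ∎

## 7. Proof of Theorem 2

Take $b$ from Proposition 11. Put $\alpha=b/(2k)$ and $\xi=n^{-\alpha}$. Then $\alpha<1/r$ and $\xi^k=n^{-b/2}$.

**The reserve.** Let $X$ be a $\xi$-random subgraph of $K_n^r\setminus G^*$. Since $\Delta(G^*)=o(n)$, Chernoff bounds show that whp the following hold:

- $\Delta(X)\le2\xi n$;
- for every vertex set $U$ with $r\le|U|<q$, there are at least $\frac12\xi^{\binom{|U|}{r-1}}n$ vertices $u\notin U$ such that all edges inside $U\cup\{u\}$ that contain $u$ lie in $X$.

If not, abort. Note that $\sum_{j=r}^{q-1}\binom j{r-1}=k-1$. Adding vertices one at a time, we see that every edge $e$ lies in at least $c_1\xi^{k-1}n^d$ blocks $Q$ with $\partial Q\setminus\{e\}\subseteq X$, where $c_1=2^{-d}/d!$.

**The absorber and the near-decomposition.** Apply Proposition 10 to $X$, obtaining $(A,\mathcal H)$. Then apply Proposition 11 to $J=K_n^r\setminus(X\cup A)$, obtaining $\mathcal M$. Abort if either of their whp conclusions fails. Otherwise the graph $Y=J\setminus\partial\mathcal M$ satisfies $\Delta(Y)\le n^{1-b}$.

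**Covering $Y$.** Go through the edges $e\in Y$ in a fixed order. Let $X_0$ be the set of edges of $X$ used so far. Choose $Q_e$ uniformly among the blocks $Q\supseteq e$ with $\partial Q\setminus\{e\}\subseteq X\setminus X_0$. Abort if $\Delta(X_0)$ ever exceeds $\xi^kn$.

Before an abort, only $O(\xi^kn^d)$ blocks contain both $e$ and an edge of $X_0$. So there are at least $\frac12c_1\xi^{k-1}n^d$ choices for $Q_e$. Each therefore has conditional probability at most $C_3\xi^{1-k}n^{-d}$, where $C_3=2/c_1$.

For an $(r-1)$-set $I$, the resulting bounds on the conditional probabilities of the events $I\subseteq Q_e$ sum over $e\in Y$ to
$$O\Big(\sum_{j\le r-1}\Delta_j(Y)\,\xi^{1-k}n^{-(r-1-j)}\Big)=O(\xi^{1-k}n^{1-b})=O(\xi^{k+1}n).$$
By Lemma 3, whp we do not abort. Let $\mathcal C=\{Q_e:e\in Y\}$.

Each block of $\mathcal C$ has exactly one edge outside $X$, and this edge determines the step at which the block is chosen. So, given the earlier stages, $\mathcal C$ is $w_X$-spread, where
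$$w_X(Q)=C_3\,\xi^{1-k}n^{-d}\ \mathbf 1\big[|\partial Q\cap X|=k-1\big].$$

**Absorbing.** Suppose that no stage aborted, which holds whp. Put $X'=X\setminus\partial\mathcal C$. Then $K_n^r$ is the disjoint union of $\partial\mathcal M$, $\partial\mathcal C$, $A$ and $X'$.

The first three graphs have decompositions; for $A$, apply Proposition 10 to the empty subgraph of $X$. As $n$ is admissible, $K_n^r$ is divisible, and hence so is $X'$. Thus $A\cup X'$ has a decomposition in $\mathcal H$. Together with $\mathcal M$ and $\mathcal C$, it forms a Steiner system
$$\mathcal D\subseteq\mathcal H\cup\mathcal M\cup\mathcal C .$$

**Spread.** By the union rule, conditionally on $X$, the family $\mathcal H\cup\mathcal M\cup\mathcal C$ is $(C_4n^{-d}+w_X)$-spread for a constant $C_4=C_4(q,r)$.

Let $\mathcal S$ be a packing. The random variables $w_X(Q)$ for $Q\in\mathcal S$ depend on disjoint sets of edges, so they are independent. Each has mean at most $C_3\xi^{1-k}n^{-d}\cdot k\xi^{k-1}=kC_3n^{-d}$. Therefore
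$$\mathbb P[\text{no abort and }\mathcal S\subseteq\mathcal D]\le\big((C_4+kC_3)\,n^{-d}\big)^{|\mathcal S|}.$$
If $\mathcal S$ is not a packing, this probability is zero.

Finally, condition on the event that no stage aborts, which has probability at least $1/2$. The resulting random Steiner system satisfies Theorem 2 with $C=2(C_4+kC_3)$. This completes the proofs of Theorems 1 and 2. ∎
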